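\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\E{{\mathcal E}}
\def\cS{{\mathcal S}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\cM{{\mathcal M}}
\def\cG{{\mathcal G}}
\def\cB{{\mathcal B}}
\def\e{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\def\vp{\varphi}
\def\Om{\Omega}
\def\La{\Lambda}
\def\pa{\partial}
\def\dd{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Honeycomb $N$-clusters for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In this paper we prove the hexagonal conjecture of Caffarelli and Lin for the first Dirichlet eigenvalue of the $p$-Laplacian, for every sufficiently large finite $p$. Among all families of $N$ disjoint open subsets of a planar domain, the regular honeycomb minimizes the sum of the eigenvalues as $N\to\infty$, and it also minimizes their maximum. Nothing is assumed about the shape, the topology or the area of the chambers. If the domain is a union of $N$ cells of the honeycomb, these cells form an exact minimizer. The proof rests on a sharp inequality on one sixth of the hexagon, obtained by working along the gradient lines of its eigenfunction. The case $p=2$ is not reached.
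\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\Om\subset\R^2$ be open and bounded, let $N\ge1$ and $1<p<\infty$. We study the optimal partition problem
\begin{equation}\label{LaN}
\La_N^{(p)}(\Om)=\inf\Big\{\sum_{i=1}^N\la_1^{(p)}(\E(i))\ \Big|\ \E=\{\E(i)\}_{i=1}^N\text{ is an $N$-cluster in }\Om\Big\},
\end{equation}
where
\[
\la_1^{(p)}(E)=\inf\Big\{\int_E|\nabla w|^p\dd x\ \Big|\ w\in W^{1,p}_0(E),\ \|w\|_{L^p}=1\Big\}.
\]
By an \textit{$N$-cluster} we mean $N$ pairwise disjoint, nonempty open sets, called \textit{chambers}. We shall always have $p>2$, so allowing quasi-open chambers would change nothing. We write $M_N^{(p)}(\Om)$ for the same infimum with the maximum in place of the sum.

Let $H$ be the regular hexagon of unit area. Filling $\Om$ with small hexagons suggests that
\begin{equation}\label{conj}
\La_N^{(p)}(\Om)\sim\la_1^{(p)}(H)\,\frac{N^{1+p/2}}{|\Om|^{p/2}},\qquad
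M_N^{(p)}(\Om)\sim\la_1^{(p)}(H)\,\frac{N^{p/2}}{|\Om|^{p/2}}\qquad\text{as }N\to\infty.
\end{equation}
For $p=2$ the first formula is the conjecture of Caffarelli and Lin \cite{CL07}, and the second is the hexagonal conjecture of \cite{HHT09}, attributed there to van den Berg. Numerical evidence is given in \cite{BBO10}. Caroccia \cite{Car17} proposed to look at the whole family \eqref{LaN}. He showed that its limit as $p\to1$ is the least sum of Cheeger constants, and he conjectured \eqref{conj} for that limit.

Sharp results have been obtained in two kinds of situation. The first is that of \textit{convex} chambers. Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV18} treated the Cheeger constant in this class, and reduced the case $p=2$ to inequalities for polygons. The polygonal Faber--Krahn inequality has recently been proved by Li \cite{Li26} and by Wang \cite{Wan26}, and \cite{Li26} derives from it the hexagonal bound for convex polygonal partitions when $p=2$.

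The second is that of the \textit{endpoints} of the range of $p$, where the problem becomes purely geometric. For $p=1$, Bucur and Fragal\`a \cite{BF19} proved the formula for the maximum, using the structure theory of \cite{Car17} and the inequality of Hales \cite{Hal01}. As $p\to\infty$, the quantity $\la_1^{(p)}(E)^{-1/p}$ tends to the inradius of $E$ \cite{JLM99}, and one finds the packing problem for discs.

For arbitrary chambers and $p=2$ there are lower bounds which improve on the Faber--Krahn inequality but are not sharp \cite{Bou15,Ste14}. To our knowledge, \eqref{conj} has not been established for any exponent $1<p<\infty$. We prove it for a half-line of exponents.

\medskip
\noindent Theorems \ref{main1} and \ref{main2}. \textit{There is $p_0<\infty$ such that, for every $p\ge p_0$, both formulas in \eqref{conj} hold in every nonempty bounded open set $\Om\subset\R^2$. If $\Om$ is made of $N$ cells of a regular honeycomb, these cells solve both problems exactly.}
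\medskip

The exponent is fixed in this statement, and the constant is exact. Comparison with disc packings determines the constant only up to a factor which is a power of $p$. The work consists in removing every error, including the exponentially small ones produced by the corners of the chambers.

Section \ref{sec2} contains the precise statements and an outline of the argument. In Section \ref{sec3} we describe the first eigenfunction of the hexagon for large $p$. Section \ref{sec4} proves the sharp inequality on one sixth of the hexagon, and Section \ref{sec5} applies it to a general cluster. The asymptotic formulas are deduced in Section \ref{sec6}.

\section{Basic definitions and honeycomb theorems}\label{sec2}
Let $K$ be the regular hexagon with centre $0$ and inradius $1$ having $e=(1,0)$ as the midpoint of a side. Thus $|K|=2\sqrt3$. We set $\la=\la_1^{(p)}(K)$.

\begin{theorem}\label{main1}
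There is $p_0<\infty$ such that the following statements hold for $p\ge p_0$.
\begin{itemize}
\item[(i)] For every nonempty bounded open set $\Om\subset\R^2$,
\[
\lim_{N\to\infty}\frac{|\Om|^{p/2}\La_N^{(p)}(\Om)}{N^{1+p/2}}=\lim_{N\to\infty}\frac{|\Om|^{p/2}M_N^{(p)}(\Om)}{N^{p/2}}=\la_1^{(p)}(H).
\]
\item[(ii)] If $\Om$ is the interior of a union of $N$ closed cells of the honeycomb generated by $K$, then $\La_N^{(p)}(\Om)=N\la$ and $M_N^{(p)}(\Om)=\la$.
\end{itemize}
\end{theorem}

This follows from an inequality valid for every $N$. Let $\Om^+$ be the union of $\Om$ and of all the discs $B(x,3)$ such that $B(x,\frac12)\subset\Om$.

\begin{theorem}\label{main2}
For $p\ge p_0$, every $N$-cluster $\E$ in a bounded open set $\Om\subset\R^2$ satisfies
\begin{equation}\label{finite}
\frac1\la\sum_{i=1}^N\la_1^{(p)}(\E(i))\ge\Big(1+\frac p2\Big)N-\frac p2\,\frac{|\Om^+|}{|K|}.
\end{equation}
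\end{theorem}

\begin{remark}
The threshold $p_0$ is an absolute constant. We use compactness and do not compute it. The original conjecture, with $p=2$, is not settled here.
\end{remark}

From now on $p$ is large and $p'=p/(p-1)$. The letters $c,C$ denote positive constants independent of $p$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. The symbol $o(1)$ refers to $p\to\infty$. We put
\[
\e=p^{-3/5},\qquad\beta=p^{-9/10},\qquad c_0=\sqrt3/2 .
\]

\subsection{The inequality on one sixth of the hexagon}
Let $T=\{0<x_1<1,\ |x_2|<x_1/\sqrt3\}\subset K$. We call $\{x_1=1\}$ its \textit{base} and the other two sides its \textit{walls}. Let $f>0$ be the first eigenfunction of $K$, with $\max f=1$. Set $u=|\nabla f|$, $n=\nabla f/u$ and, for $|\tau|<1/\sqrt3$,
\[
g(\tau)=u(1,\tau)^{p-1},\qquad F=\int g\dd\tau,\qquad \dd\nu=F^{-1}g\dd\tau .
\]
Thus $\nu$ is the normalized flux of $f$ through the base. Finally let $G(s)=(s_+^p-0.9^p)_+$.

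\begin{definition}\label{adm}
Fix $C_0>0$. A triple $(T',\Psi,U)$ is \textit{admissible} if the following hold.
\begin{itemize}
\item[(a)] $T'$ is the intersection of $T$ with finitely many half-planes whose inner normals make an angle at most $\pi/6$ with $e$, and $t:=\dist(0,T')\le C_0\e$.
\item[(b)] $\Psi:T\to\R^2$ is Lipschitz, it is the identity on $\{x_1\le0.95\}$, and $d:=\|D\Psi-\mathrm{Id}\|_\infty\le C_0\e$.
\item[(c)] $U\in W^{1,p}(T')$ satisfies
\begin{gather}
1-|x|-C_0\e\le U(x)\le|x-2e|-1+C_0\e,\label{obst}\\
|U(x)-U(x')|\le\Big(1+C_0\frac{\log p}p\Big)|x-x'|^{1-2/p}\quad\text{if }x_1,x_1'\le0.7.\label{hold}
\end{gather}
\item[(d)] $\Delta:=\big|\int_{T'}G(U)\big/\int_TG(f)-1\big|\le C_0p^{-1/10}$.
\end{itemize}
\end{definition}

Note that $T\setminus\overline{B(0,2t)}\subset T'$. With $M=D\Psi$ and $j=\det M$, define
\begin{align*}
\cD(\Psi)&=\frac1F\int_T\Big[(p-1)u^p\big(|Mn|^{p'}j^{1-p'}-1\big)+\la f^p(j-1)\Big]\dd x,\\
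\cS&=\frac1F\int_{T'}\big(|M^{-T}\nabla U|^p-\la U_+^p-p^5U_-^p\big)j\dd x+p\int U(1,\tau)\dd\nu+\cD(\Psi).
\end{align*}
We have $\cS=0$ for the triple $(T,\mathrm{id},f)$.

\begin{theorem}\label{main3}
For every $C_0$ there are $c,C>0$ such that, for $p$ large, every admissible triple satisfies
\begin{equation}\label{tri}
\cS\ge c\min\{pt,p^2t^2\}-C(\Delta^2+d^2).
\end{equation}
Moreover, if $U(x)\ge1-C_0\frac{\log p}p$ at some $x\in\overline{T'}$, then
\begin{equation}\label{tri2}
\cS\ge p\,x_1-C\log p .
\end{equation}
\end{theorem}

\subsection{The role of the boundary term}
No boundary condition is imposed on $U$, and this is what allows arbitrary chambers. After rescaling, each relevant chamber contains a disc of radius almost $1$. In the Voronoi cell of this disc we take for $U$ the eigenfunction of the chamber minus those of the other chambers. On a common side of two cells, the two functions have nonpositive sum, so the terms $p\int U\dd\nu$ can be discarded after summation. The term $\cD(\Psi)$ reproduces the first variation of the area.

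\begin{remark}
Several ideas in this scheme come from earlier work. Correction terms which cancel between adjacent cells are the basis of \cite{Hal01}. The splitting into defects and a nearly rigid region is the usual strategy in crystallization \cite{The06}. Polygons are decomposed into triangles with different apexes in \cite{SZ04}, and into convex pieces with mixed boundary conditions in \cite{Li26,Wan26}. We also use Picone's identity \cite{AH98}. The main difficulty here is that $\cS$ is not convex in $U$. We overcome it by showing that, for large $p$, the gradient lines of $f$ are so strongly coupled that they behave as a single line.
\end{remark}

\section{The first eigenfunction of the hexagon}\label{sec3}

\subsection{Technical tools}
The function $f$ is unique \cite{Lin90}, so it has the symmetries of $K$. It is of class $C^1$ \cite{Tol84} and smooth where $u\ne0$. Its logarithm is concave (\cite{Sak87}; polygons follow by approximation). By odd reflection and Hopf's lemma \cite{Vaz84}, it is smooth with $u>0$ up to the open sides of $K$. The set of its maximum points is convex, symmetric and without interior. Hence $0$ is the only critical point.

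By symmetry and log-concavity, in $T$ the vector $-\nabla f$ makes an angle at most $\pi/6$ with $e$, and $f$ is nonincreasing in $|x_2|$. A gradient line of $f$ in $T$, called simply a \textit{line}, runs from $0$ to a point $(1,\tau)$, and its distance from each wall does not decrease on the way. We use as coordinates on $T$ the \textit{level} $a=f\in(0,1)$ and the \textit{label} $\tau$. The Euclidean metric becomes $u^{-2}\mathrm da^2+J^2\mathrm d\tau^2$. Since the level sets are convex, $J$ is nonincreasing in $a$, so $J\le1$. Put $\Phi=u^{p-1}J/g$. The equation for $f$ reads $\pa_a(u^{p-1}J)=-\la a^{p-1}J/u$. Thus $\Phi$ decreases from $1$ to $0$ as $a$ goes from $0$ to $1$, and
\begin{equation}\label{meas}
u^p\dd x=F\,\Phi\dd a\dd\nu,\qquad\dd\mu:=\la F^{-1}f^{p-1}\dd x=|\Phi_a|\dd a\dd\nu .
\end{equation}
In particular $\mu$ is a probability measure on $T$. Let $L=(\la/(p-1))^{1/p}$. From $J_a\le0$ and the equation we get
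\begin{equation}\label{P}
a\longmapsto u^p+L^pa^p\quad\text{is nondecreasing on every line.}
\end{equation}
This quantity is the $P$-function of Payne and Philippin \cite{PP79}. We also set
\[
u_*(a)=\frac{c_0a}{1-c_0+c_0a}.
\]

\begin{lemma}\label{basic}
The following hold in $T$.
\begin{itemize}
\item[(i)] $1\le L\le1+C\frac{\log p}p$, $\ u\le L$, $\ 1-L|x|\le f\le L(1-x_1)$ and $f\gtrsim(1-x_1)^C$.
\item[(ii)] $f\le\exp(2/\la-x_1)$.
\item[(iii)] If $f\le0.8$, then $u\ge2^{-1/p}c_0f/(1-x_1)\ge(1-o(1))u_*(f)$. If $f\le\frac12$, then $1-\Phi\le e^{-cp}$.
\item[(iv)] On the walls, $u\le0.98$ for $x_1\ge0.95$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By \eqref{P} we have $u\le L$. This gives the two linear bounds and $L\ge1$. The test function $(1-|x|)_+$ gives $\la\lesssim p^2$. Comparison with the radial $p$-harmonic function in a punctured disc gives $f\ge f(x)/4$ in $B(x,\frac12\dist(x,\pa K))$. Iterating along a ray from $0$ yields the last bound.

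(ii) Rearrange $f$ on each circle centred at $0$, so that it increases with the angle from each apothem to the adjacent walls. This preserves the support and the $L^p$ norm, and does not increase the energy \cite{Kaw85}. By uniqueness $f$ is already so arranged. Hence $f\ge f(se)$ in $B(0,s)$. Comparison with the radial solution of $-\Delta_pw=\la f(se)^{p-1}$ gives $(u/f)^{p-1}\ge\la s/2$ at $se$. So $u\ge f$ on the axis for $s\ge2/\la$, and (ii) follows.

(iii) The line from $x$ to the base has length at most $(1-x_1)/c_0$. On it, by \eqref{P}, the gradient is at most $2^{1/p}\max\{u(x),Lf(x)\}$. Therefore
\[
\max\{u,Lf\}\ge2^{-1/p}c_0f/(1-x_1),\qquad 1-x_1\le1-c_0|x|\le1-c_0(1-f)/L .
\]
For $f\le0.8$ the maximum must be $u$. For $f\le\frac12$ we get $u\ge1.5f$. Now $|\Phi_a|/\Phi=\la(a/u)^{p-1}/u$, and $\int\mathrm da/u$ is the length of the line. The bound on $1-\Phi$ follows.

(iv) The part of a wall with $0.5\le x_1\le0.95$ has length $0.45/c_0$, and $f\le L/2$ there. So it contains a point where $u\le0.963L$. Now use \eqref{P}.
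\end{proof}

\subsection{The concentration of the flux}
For a given label put $u_0=u(1,\tau)$, $b=-\log u_0$ and $a_0=u_0/L$. Let $s_0$ be the value of $x_1$ at the level $a_0$, and write the line as a graph $x_2=\gamma(x_1)$. By \eqref{P},
\begin{equation}\label{speed}
u\ge L(a_0^p-a^p)^{1/p}\qquad\text{for }a\le a_0.
\end{equation}

\begin{lemma}\label{beam}
The function $g$ is even and log-concave, and
\[
g(\tau)\lesssim e^{-cp\tau^2},\qquad F\approx p^{-1/2},\qquad\la\approx p^{3/2},\qquad\int|b|\dd\nu\lesssim\frac1p .
\]
On every line
\begin{equation}\label{kin}
s_0\le b+C\frac{\log p}p,\qquad\int_{s_0}^1\gamma'(s)^2\dd s\lesssim|b|+\frac1p .
\end{equation}
Moreover $u\ge0.68$ on $\{f\ge0.45,\ x_1\ge1/p\}$.
\end{lemma}
\begin{proof}
The function $u_0(\tau)=\lim_{s\to0}f(1-s,\tau)/s$ is log-concave. By \eqref{speed}, the part of the line below the level $a_0$ has length at most
\[
L^{-1}\int_0^1(1-s^p)^{-1/p}\dd s=L^{-1}+O(p^{-2}).
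\]
By Lemma \ref{basic}(ii), $s_0\le b+\log L+2/\la$. Hence this length exceeds $1-s_0$ by at most $b+C/p$. Since $|\gamma'|\le1$, this proves \eqref{kin} and $b\ge-C/p$. It also gives $|\tau|\le s_0+C(b+C/p)^{1/2}$. So $b\ge c\tau^2-C/p$, which is the bound on $g$, and $F\lesssim p^{-1/2}$.

Consider a ray from $0$ making an angle at most $p^{-1/2}$ with $e$. Its length in $T$ is $1+O(1/p)$ and $\int u\dd r\ge1$, so H\"older's inequality gives $\int u^pr\dd r\ge c$. Hence $F\ge\int_Tu^p\gtrsim p^{-1/2}$. Lemma \ref{basic} gives $\int_Tf^{p-1}\approx p^{-2}$, so $\la\approx p^{3/2}$. The bound on $\int|b|\dd\nu$ follows from $g|\log g|\lesssim\sqrt g$.

For $f\le0.8$ the last claim follows from $u_*(0.45)>0.74$. For $f\ge0.8$ use log-concavity: $u/f\ge-\log f/|x|\ge c_0(1-2/(\la x_1))$.
\end{proof}

For $0\le\eta<\frac12$, let $I_\eta$ be the symmetric interval of labels with $\nu(I_\eta)=1-2\eta$.

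\begin{lemma}\label{hardy}
We have $g\gtrsim\eta$ on $I_\eta$. There is a function $\varpi$, independent of $p$, with $\varpi(0^+)=0$ and the following property. Let $I\ni0$ be an interval, let $\psi$ be absolutely continuous on $I$ with $\psi(0)=0$, and let $E=p^{-1}\int_I\psi_\tau^2\dd\nu$. Then
\[
\int_I\psi^2\dd\nu\lesssim E,\qquad\int_{I\setminus I_\eta}\psi^2\dd\nu\le\varpi(\eta)E,\qquad\sup_{I\cap I_\eta}\psi^2\le\frac{\varpi(\eta)}\eta E .
\]
\end{lemma}
\begin{proof}
Write $\dd\nu=e^{-V(s)}\dd s$ with $s=\sqrt p\,\tau$, and consider $s\ge0$. By Lemma \ref{beam}, $V$ is convex and even, $V\ge cs^2-C$, and $|V(0)|\le C$. As $V'(s)\ge(V(s)-V(0))/s$, we have $V'\ge1$ for $s\ge C$, and $V'\to\infty$ when $V\to\infty$, uniformly in $p$. Also
\[
\int_s^\infty e^{-V}\le\min\{C,1/V'(s)\}\,e^{-V(s)} .
\]
This gives $g\gtrsim\eta$ on $I_\eta$. It also shows that $\eta\sup_{I_\eta}e^{V}\to0$ as $\eta\to0$, uniformly in $p$. Next,
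\[
\psi(s)^2e^{-V(s)}+\int_0^sV'\psi^2e^{-V}=2\int_0^s\psi\psi'e^{-V},
\]
and $\psi^2e^{-V}\lesssim E$ for $s\le C$, because $e^{-V}$ is nonincreasing. It follows that
\[
\int_I(1+|V'|)\psi^2\dd\nu+\sup_I\psi^2e^{-V}\lesssim E .
\]
This proves the first and the third inequality. For the second, split $I\setminus I_\eta$ according to whether $|V'|\ge A$ or not. We obtain the bound $(C/A+C_A\eta)E$ for every $A$.
\end{proof}

The next lemma says that near the centre the lines are much closer to each other than at the base. It is the source of the strong coupling mentioned above.

\begin{lemma}\label{focus}
For every $0<\kappa<\frac12$,
\[
\lim_{\rho\to0}\ \limsup_{p\to\infty}\ \frac1\rho\sup_{1-2\rho\le a\le1-\rho}\int_{I_\kappa}J(a,\tau)^2\dd\nu=0 .
\]
Moreover, for fixed $\rho$ and large $p$, we have $u^p\ge c_\kappa$ and $\Phi\ge\frac12$ when $\tau\in I_\kappa$ and $a\le1-\rho$.
\end{lemma}
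\begin{proof}
In this proof constants depend on $\kappa$. Fix a small $s_1>0$ and consider $\tau\in I_{\kappa/2}$ and $a\le1-s_1$. Here $|b|\lesssim1/p$, so \eqref{speed} gives $u^p\gtrsim1$. Thus $\Phi_a$ and $1-\Phi$ are exponentially small in $p$. This proves the last claim. The function $Z=u^{2-p}$ satisfies $Z\approx J\le1$ and $Z\gtrsim1/p$.

The flatness of the metric reads $\pa_a(uJ_a)+\pa_\tau(J^{-1}\pa_\tau u^{-1})=0$. In the variable $w=\nu((-\infty,\tau])$ it becomes
\begin{equation}\label{Zeq}
\pa_a(Z_a+E_1)+k\,\pa_w(Z^{-2}Z_w+E_2)=0,\qquad k=\frac1{(p-1)F^2}\approx1,
\end{equation}
with $E_1=(\Phi-1)Z_a+\frac{p-2}{p-1}\Phi_aZ$ and $E_2=(\Phi^{-1}-1)Z^{-2}Z_w$. The convex function $h=-\log f$ satisfies
\[
\operatorname{tr}D^2h+(p-2)D^2h(n,n)=\la|\nabla h|^{2-p}+(p-1)|\nabla h|^2 .
\]
So, for $a\ge\frac12$, the quantities $D^2f$, $Z_a$ and $Z_w$ are bounded by a power of $p$, and $E_1,E_2$ are exponentially small.

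Let $\chi(w)\in[0,1]$ be a smooth cutoff equal to $1$ on $I_\kappa$ and supported in $I_{\kappa/2}$. Let $\Theta$ be smooth and convex, with $\Theta=0$ on $(-\infty,0]$, $\Theta'\le1$, $\Theta''\lesssim p$ and $\Theta(z)\ge z-1/p$. Put $s=1-a\in[s_1,\frac12]$ and
\[
B(s)=As^{2/3},\qquad m(s)=\int\Theta(Z-B)\chi\dd w .
\]
We take $A$ so large that $m(\frac12)=0$. Differentiate twice, use \eqref{Zeq}, and integrate by parts in $w$. Apart from exponentially small errors, the terms containing $\Theta''$ or $B''$ are nonnegative. The remaining term is
\[
k\int\chi'\,\Theta'(Z-B)\frac{Z_w}{Z^2}\dd w=-k\int\chi''\Big(\int_B^Z\frac{\Theta'(z-B)}{z^2}\dd z\Big)\dd w\ge-\frac CB .
\]
The derivative of $\int\Theta'(Z-B)E_1\chi\dd w$ is absorbed by changing $m$ by $o(1)$. So $m(s)+CA^{-1}s^{4/3}$ is within $o(1)$ of a convex function, and
\[
m(s)\le m(s_1)+Cs_1^{4/3}+Cs/A+o(1).
\]
By \eqref{kin}, the arc $\{a=1-s_1,\ \tau\in I_{\kappa/2}\}$ has length $\lesssim(s_1/p)^{1/2}+\frac{\log p}p$. Hence $m(s_1)\lesssim\sqrt{s_1}+o(1)$. Letting $s_1\to0$, we obtain
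\[
\limsup_{p\to\infty}\sup_{\rho\le s\le2\rho}\int Z^2\chi\dd w\lesssim A^2\rho^{4/3}+\rho/A .
\]
Divide by $\rho$, let $\rho\to0$, and then let $A\to\infty$.
\end{proof}

Finally, we show that at the scale $1/p$ the graph of $f$ is a pyramid.

\begin{lemma}\label{pyr}
There is $\ell\in[p^{-0.15},p^{-0.1}]$ such that the points $z(\tau)=(\ell,\gamma(\ell))$ satisfy
\begin{equation}\label{sect}
\int\Big(\frac{z_2^2}\ell+|f(z)-1+\ell|\Big)\dd\nu=o(1/p).
\end{equation}
Moreover $\int_Tf^p$ and $\int_Tf^{p-1}$ are both equal to $(1+o(1))\int_Te^{-px_1}\dd x$.
\end{lemma}
\begin{proof}
Put $\omega=(\log p)^2/p$. The labels with $b>\omega$ have $\nu$-measure smaller than any power of $p$, and we discard them. For the others $s_0\lesssim\omega$. By Hardy's inequality and Lemma \ref{beam},
\[
\iint_{s_0}^1\frac{(\gamma(s)-\gamma(s_0))^2}{s}\,\frac{\mathrm ds}s\dd\nu\lesssim\frac1p .
\]
So $\int z_2^2/\ell\dd\nu\lesssim1/(p\log p)$ for some $\ell$ in the stated range. The bound $f(z)\ge1-L|z|$ gives $f(z)\ge1-\ell-z_2^2/\ell-o(1/p)$. Conversely, \eqref{speed} gives $\ell-s_0\le(a_0-f(z))/u_0+Cp^{-2}$, and Lemma \ref{basic}(ii) gives $a_0\le1-s_0+o(1/p)$. Thus $f(z)\le1-\ell+o(1/p)$, and \eqref{sect} follows.

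By log-concavity, $u/f$ increases as one descends along a line. Where $u/f\le1-2\omega$ we have $\Phi\le(1-2\omega)^{p-1}/g=o(1)$, so these points have $\mu$-measure $o(1)$. Let $x$ be any other point, with $x_1\le\ell$. Between $x$ and $z$ we have $u\ge1-C\omega$: use \eqref{speed} below the level $a_0(1-1/p)$, and the monotonicity of $u/f$ above it. Hence $f(x)\ge f(z)+\ell-x_1-o(1/p)$. Together with \eqref{sect} and Lemma \ref{basic}(ii), this shows that $p(f-1+x_1)\to0$ in $\mu$-measure. The density of $\mu$ is at least $c_Ap^2$ on $\{|x|\le A/p\}$, for every $A$. We conclude by dominated convergence in the variable $px$.
\end{proof}

\section{The sharp inequality on the triangle}\label{sec4}
In this section $(T',\Psi,U)$ is admissible, and constants may depend on $C_0$.

\subsection{Technical lemmas}
A line meets $T'$ in the levels $0<a<a_*(\tau)$. Put
\[
\de=U-a,\quad v=\frac Ua,\quad W=\frac{U_\tau}{uJ},\quad Y_1=pU-(p-1)a,\quad Y_2=a^{1-p}U_+^p .
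\]
Then $Y_2\ge Y_1$. Let $\mathsf B(\xi,\xi_0)=|\xi|^p-|\xi_0|^p-p|\xi_0|^{p-2}\xi_0\cdot(\xi-\xi_0)$. We define two nonnegative remainders,
\[
R_1=u^{-p}j\,\mathsf B(M^{-T}\nabla U,\xi_0),\quad\text{where }|\xi_0|^{p-2}\xi_0=u^{p-1}Mn/j,
\]
and, where $\Psi$ is the identity and $U>0$,
\[
R_2=\mathsf B\big((U_a,W),(v,0)\big).
\]
On the latter set $R_1=\mathsf B((U_a,W),(1,0))$ and
\begin{equation}\label{two}
u^{-p}|\nabla U|^p=R_1+\pa_aY_1=R_2+\pa_aY_2 .
\end{equation}
The second expression is Picone's identity. By \eqref{obst}, formula \eqref{two} holds at all levels $a\ge0.2$. The term $\cD$ has been chosen so that, by \eqref{meas},
\begin{equation}\label{SL}
\cS=\int\cL\dd\nu-\mathrm{Err},\qquad\cL(\tau)=\int_0^{a_*}\big[\Phi(R_1+\pa_aY_1)+\Phi_aY_2\big]\dd a+Y_1\big|_{a=0},
\end{equation}
where $\mathrm{Err}=F^{-1}\int_{T'}[\la(j-1)(U_+^p-f^p)+p^5jU_-^p]\dd x$.

\begin{lemma}\label{rem}
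At levels $a\ge0.2$ we have
\begin{align}
R_1&\ge\tfrac p2(\de_a^2+W^2),& p|\de_a|&\lesssim R_1^{1/2}+R_1,\label{R1}\\
R_2&\ge\tfrac p2v^{p-2}W^2,& |\pa_av^p|&\lesssim(v^pR_2)^{1/2}+R_2,\qquad(U_a)_+^p\lesssim R_2+v^p.\label{R2}
\end{align}
At all levels there is a vector $\xi$, with $|\xi-\nabla\de|\lesssim d\,u$, such that
\begin{equation}\label{R3}
u^pR_1\gtrsim u^{p-2}|\xi|^2+(2+Cd)^{-p}|\xi|^p .
\end{equation}
If $\bar a\ge0.2$ and $R=\int_{\bar a}^{a_*}\Phi R_2\dd a$, then
\begin{equation}\label{long}
\int_{\bar a}^{a_*}|v^p-v(\bar a)^p|\,|\Phi_a|\dd a\lesssim\big((1-\bar a)v(\bar a)^pR\big)^{1/2}+R .
\end{equation}
\end{lemma}
\begin{proof}
Convexity in $|\xi|^2$ gives $\mathsf B\ge\frac p2|\xi_0|^{p-2}|\xi-\xi_0|^2$, and $\mathsf B\ge2^{1-p}|\xi-\xi_0|^p$ by \cite{Lin90}. For real $s$, the quantity $|s|^p-1-p(s-1)$ is at least $c\min\{p|s-1|,p^2|s-1|^2\}$, and at least $\frac12s_+^p-C$. These facts give \eqref{R1}--\eqref{R3}, with $\xi=\nabla U-M^T\xi_0$. By \eqref{R2}, $\pa_a(\Phi v^p)\lesssim\Phi v^p+\Phi R_2$. Hence $\Phi v^p\lesssim v(\bar a)^p+R$ above the level $\bar a$. The left side of \eqref{long} is at most $\int\Phi|\pa_av^p|\dd a$, and we conclude by \eqref{R2} and the Cauchy--Schwarz inequality.
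\end{proof}

\begin{lemma}\label{low}
We have $\max\{|U|,f\}\le0.8\,u_*(f)$ where $0.1\le f\le0.5$, and $|U|\le0.302$ where $f\le0.1$. For fixed $\rho$ and large $p$, we have $|U|\le1-c\rho$ where $f\le1-\rho$.
\end{lemma}
\begin{proof}
At the level $a$ we have $|x|\ge(1-a)/L$ and $x_1\ge c_0|x|$. So \eqref{obst} gives
\[
-0.16\le U\le\sqrt{(1-a)^2-2\sqrt3(1-a)+4}-1+o(1).
\]
The main term is convex and increasing in $a$. Its values at $0.1$, $0.5$ and $1$ are $0.3008\ldots$, $0.5868\ldots$ and $1$. The concave function $0.8u_*$ exceeds $0.314$ at $0.1$ and $0.61$ at $0.5$.
\end{proof}

The next lemma proves Theorem \ref{main3} up to an error $o(1)$.

\begin{lemma}\label{rough}
With $\ell$ and $z$ as in Lemma \ref{pyr}, let
\[
\bar U=p\int(U(z)-1+\ell)\dd\nu,\qquad\cR_0=\iint_{\{x_1>\ell\}}\Phi R_1\dd a\dd\nu .
\]
Then
\[
\cS\ge\cR_0+\bar U-o(1),\qquad\bar U\ge c\min\{pt,p^2t^2\}-o(1),
\]
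and $pU(x)\le p(1-x_1)+\bar U+o(1)$ wherever $U(x)\ge1-\e$. In particular \eqref{tri2} holds.
\end{lemma}
\begin{proof}
By Definition \ref{adm}(d), $\la F^{-1}\int_{T'}U_+^p=1+o(1)$. The quantities $\mathrm{Err}$ and $\mu(x_1>\ell)=\int(1-\Phi(z))\dd\nu$ are smaller than any power of $p$. In \eqref{SL}, drop the gradient term on $\{x_1<\ell\}$ and integrate by parts on the rest. We find
\[
\cS\ge\cR_0+\int Y_1(z)\dd\nu-1-o(1).
\]
By \eqref{sect} this is the first claim.

If $U(x)\ge1-\e$, then $|x|\lesssim\e$ by \eqref{obst}, and \eqref{hold} gives
\[
U(x)\le U(z)+\ell-x_1+C(\e^2+z_2^2)/\ell+o(1/p).
\]
Since $\e^2/\ell=o(1/p)$, averaging with respect to $\nu$ gives the pointwise bound. The points where $U<1-\e$ carry negligible mass. So, by Lemma \ref{pyr},
\[
1-o(1)\le e^{\bar U+o(1)}\int_{T'}e^{-px_1}\dd x\Big/\int_Te^{-px_1}\dd x .
\]
As $T'$ does not meet $B(0,t)$, the second claim follows.
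\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Suppose that \eqref{tri} fails. Then there are admissible triples, with $p\to\infty$, which violate it with constants $c\to0$ and $C\to\infty$. We work along this sequence.

Let $\sigma>0$ be small. We fix $\kappa\le\sigma$ with $\varpi(\kappa)\le\sigma$. Two more numbers $\rho\le\sigma$ and $\vartheta\le\sigma^2$ are fixed below. The constants in $\lesssim$ do not depend on these parameters, while the rate in $e^{-cp}$ may depend on them.

\medskip
\textit{Step one: $U$ is close to $f$.} By Lemma \ref{rough},
\begin{equation}\label{small}
pt\to0,\qquad\cR_0\to0,\qquad\bar U\to0 .
\end{equation}
So $\int p\de(z)\dd\nu\to0$. Outside a negligible set of labels we have $\Phi\ge\frac12$ on $\{x_1>\ell\}$. Hence, by \eqref{R1}, the variation of $p\de$ along a line, between $z$ and the level $0.2$, tends to $0$ in $L^1(\nu)$. At some level in $[0.2,0.3]$ we have $\int pW^2\dd\nu\to0$. There the variance of $p\de$ tends to $0$, by Lemma \ref{hardy} and $|\de_\tau|\le2|W|$. We conclude that
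\begin{equation}\label{L1}
p\de(a,\cdot)\to0\quad\text{in }L^1(\nu),\text{ uniformly for }0.2\le a\le1-\rho .
\end{equation}

Since $\int U_+^p\approx p^{-2}$, the pointwise bound of Lemma \ref{rough} forces $U\ge1-C/p$ at some point of $B(0,C/p)$. By \eqref{hold}, $Y_2\gtrsim1$ on $\overline{T'}\cap\overline{B(0,2t)}$. Therefore
\begin{equation}\label{gain}
\int(\Phi Y_2)(a_*)\dd\nu\gtrsim\mu(T\setminus T')\approx p^2t^2 .
\end{equation}

\medskip
\textit{Step two: the cuts.} On each line we shall use $R_2$ above a certain level $\bar a(\tau)$, the \textit{cut}, and $R_1$ below it. Put $\vp=p\log v$. Let $\psi$ be the truncation of $\vp$ to $[-1,1]$, and let $\Gamma=pW^2\mathbf 1_{\{|\vp|<1\}}$. At levels $a\ge0.4$,
\[
p^{-1}\psi_\tau^2\lesssim J^2\Gamma,\qquad\Gamma\lesssim\min\{R_1,R_2\}.
\]
Define
\[
Q_1=\int_{1-2\rho}^{1-\rho}\int_{I_\kappa}\Gamma\dd\nu\dd a,\qquad Q_2(\eta)=\int_{0.45}^{0.5}\int_{I_\eta}\Gamma\dd\nu\dd a .
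\]
Both are $\lesssim\cR_0\to0$. As $Q_2$ is continuous and nonincreasing, there is $\eta\ge0$ with
\[
\eta=\vartheta\,Q_2(\eta),
\]
and $\eta\to0$. Choose levels $a_1\in[1-2\rho,1-\rho]$ and $a_2\in[0.45,0.5]$ at which the inner integrals in $Q_1$ and $Q_2(\eta)$ do not exceed their averages. We set $\bar a=a_1$ on $I_\kappa$ and $\bar a=a_2$ on $I_\eta\setminus I_\kappa$. The lines with labels outside $I_\eta$ are called \textit{exceptional}; there are none if $\eta=0$. Their cuts $\bar a\ge0.4$ are chosen in Step three.

Fix a nonincreasing function $\zeta$ with $\zeta=1$ on $[0,0.3]$, $\zeta=0$ on $[0.4,1]$ and $|\zeta'|\lesssim\sqrt\zeta$. Let
\[
R(\tau)=\int_0^{\bar a}\Phi R_1\dd a+\int_{\bar a}^{a_*}\Phi R_2\dd a,
\]
with $\zeta R_1$ in place of $R_1$ on the exceptional lines, and let $\cR=\int R\dd\nu$. Integrating by parts in \eqref{SL} and using \eqref{two}, we find on $I_\eta$
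\begin{equation}\label{Lreg}
\cL=R+(\Phi Y_2)(a_*)-\big(\Phi(Y_2-Y_1)\big)(\bar a)-\int_0^{\bar a}|\Phi_a|(Y_2-Y_1)\dd a .
\end{equation}
On an exceptional line we first multiply the gradient term below the cut by $\zeta$. Since $Y_1\ge-p|\de|$, we find
\begin{equation}\label{Lexc}
\cL\ge R+(\Phi Y_2)(a_*)-(\Phi Y_2)(\bar a)-\int|\zeta'|\,p|\de|\dd a-\int_0^{\bar a}|\Phi_a|(Y_2-\zeta Y_1)\dd a .
\end{equation}
We have to absorb the negative terms. Note that $Q_1+Q_2(\eta)\lesssim\cR$, so $\eta\lesssim\vartheta\cR$.

At the level $a_1$, the Cauchy--Schwarz inequality gives
\[
(\operatorname{osc}_{I_\kappa}\psi)^2\le C_\kappa\Big(\int_{I_\kappa}J^2\dd\nu\Big)\frac{Q_1}\rho .
\]
By Lemma \ref{focus} we can fix $\rho$ so that this is at most $\sigma Q_1$. At the level $a_2$, Lemma \ref{hardy} gives $(\operatorname{osc}_{I_\eta}\psi)^2\lesssim\varpi(\eta)/\vartheta\to0$; if $\eta=0$ the oscillation vanishes. In view of \eqref{L1}, $\psi\to0$ uniformly on both arcs. In particular $\psi=\vp$ there.

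Let $\vp_0=\vp(a_1,0)$ and $\cM=\cR+\vp_0^2$. Follow the lines of $I_{1/4}$ down from $a_1$, and use \eqref{R1} together with $\cR_0\to0$. This gives $\int_{I_{1/4}}p|\de|\dd\nu\lesssim\cM^{1/2}$ at every level in $[0.2,0.5]$. Combining this bound with Lemma \ref{hardy}, applied to $\vp$ at the level $a_2$ and to $p\de$ at the levels in $[0.2,0.4]$, we obtain
\begin{equation}\label{cuts}
\int_{I_\eta}|\vp(\bar a)-\vp_0|^2\dd\nu\lesssim\sigma\cM,\qquad\int_{0.2}^{0.4}\zeta\int p^2\de^2\dd\nu\dd a\lesssim\cM .
\end{equation}
Since $Y_2-Y_1\lesssim\vp^2$ when $|\vp|\le1$, it follows that
\begin{equation}\label{loss1}
\int_{I_\eta}(Y_2-Y_1)(\bar a)\dd\nu+\int_{I_\eta^c}\int|\zeta'|\,p|\de|\dd a\dd\nu\lesssim\vp_0^2+\sigma\cM+(\eta\cM)^{1/2}\lesssim\vp_0^2+\sigma\cM .
\end{equation}

Let $Z\subset T'$ consist of the levels below $\bar a$ on the lines of $I_\eta$, and of the levels below $0.3$ on the exceptional lines. On $Z$ we have $\Phi\ge\frac12$. So \eqref{cuts} and \eqref{R3} give
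\begin{equation}\label{supde}
\int\sup_{a:\,(a,\tau)\in Z}\de^2\dd\nu\lesssim\cM+d^2 .
\end{equation}

\medskip
\textit{Step three: the exceptional lines.} Assume $\eta>0$. We show that the cuts and $\vartheta$ can be chosen so that
\begin{equation}\label{loss2}
\int_{I_\eta^c}\Big[v(\bar a)^p+\int_{0.3}^{\bar a}|\Phi_a|(Y_2+\zeta|Y_1|)\dd a\Big]\dd\nu\lesssim\sigma\cR .
\end{equation}
We treat the positive labels, the negative ones being symmetric. Since $|\Phi_a|\le\la a^{p-1}u^{-p}$, Lemmas \ref{basic}(iii) and \ref{low} show that the levels in $[0.3,0.5]$ contribute at most $e^{-cp}\eta$ to the inner integral.

For a line $x_2=\gamma(s)$, let $w(s)=s/\sqrt3-\gamma(s)$ be the width of the region $\Sigma_\gamma$ between the line and the upper wall. Then $0\le w'\le1/\sqrt3$. Let $f_\gamma(s)=f(s,\gamma(s))$, and let $s_2$ be defined by $f_\gamma(s_2)=a_2$. Let $s_1$ be the first $s$ at which $w(s)=1/p$ or $s=s_2$. If $s_1<s_2$, the last claim of Lemma \ref{beam} gives
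\[
f_\gamma(s)+1.01\,w(s)\le f_\gamma(s_1)+1.01/p-0.09(s-s_1)\qquad\text{on }[s_1,s_2].
\]
Moreover $\Sigma_\gamma\cap\{x_1\le s_1\}$ contains a set of area $\gtrsim p^{-2}$ on which $f\ge f_\gamma(s_1)-C/p$. Therefore
\begin{equation}\label{wedge}
\frac\la F\int_{s_1}^{s_2}w\,(f_\gamma+1.01w)^p\dd s\lesssim\mu(\Sigma_\gamma\cap\{x_1\le s_1\}).
\end{equation}

We now select a good line. Apply \eqref{wedge} to the line with $\mu(\Sigma_\gamma)=C_1\eta$. On $\Sigma_\gamma$ we have $f\le f_\gamma(x_1)$, and the levels below $a_2$ carry only an exponentially small fraction of $\mu(\Sigma_\gamma)$. So a fixed fraction $c$ of $\mu(\Sigma_\gamma)$ lies above the level $a_2$ and within vertical distance $1/p$ of the wall. In other words, the $\nu$-average of $\Phi$ over the lines of $\Sigma_\gamma$, each evaluated at its own $s_1$, is at least $c$. Take $C_1=4/c$. Then the non-exceptional lines of $\Sigma_\gamma$ with $\Phi\ge c/4$ at $s_1$ have measure at least $\eta$. Among them we choose one, again called $\gamma$, with $R\lesssim\cR/\eta$. Its cut is $a_2$, and $\mu(\Sigma_\gamma)\lesssim\eta$.

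Let $\bar v$ be the maximum of $1$ and of the values of $v$ on $\gamma$ for $s_1\le s\le s_2$. We claim that
\begin{equation}\label{vbar}
\bar v^p\le\sigma\cR/\eta+C_\sigma .
\end{equation}
Suppose $\bar v^p>\max\{1,\sigma\cR/\eta\}$. By \eqref{R2}, $\int(U_a)_+^p\dd a\lesssim\bar v^p/\sigma$ on this part of $\gamma$. Let $a$ be the level at which $\bar v$ is attained. Since $\vp(a_2)\le1$, H\"older's inequality gives
\[
a\bar v\le a_2e^{1/p}+(a-a_2)^{1-1/p}(C/\sigma)^{1/p}\bar v\le a_2+(a-a_2)\bar v+C_\sigma\bar v/p .
\]
Thus $\bar v\le1+C_\sigma/p$, which proves the claim.

We cut the exceptional lines at $x_1=s_1$. They all lie in $\Sigma_\gamma$, and this section lies in $T'$ because $s_1\ge1/p$ and $pt\to0$. By \eqref{hold}, $v^p\lesssim\bar v^p$ on the section. Also by \eqref{hold}, $U\le\bar v(f_\gamma+1.01w)$ on $\Sigma_\gamma\cap\{s_1<x_1<s_2\}$, and this set contains all exceptional points between the cut and the level $0.5$. By \eqref{wedge}, the left side of \eqref{loss2} is $\lesssim\bar v^p\eta$. Now \eqref{vbar} gives \eqref{loss2}, if $\vartheta$ is small enough.

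\medskip
\textit{Step four: the value of $\vp_0$.} Let $v_0=e^{\vp_0/p}$. We claim that
\[
\frac\la F\int_{T'\cap\{f>1/2\}}|U^p-v_0^pf^p|\dd x\lesssim(\sigma\cM)^{1/2}+\cR .
\]
Above the cuts, on the lines of $I_\eta$, this follows from \eqref{long} and \eqref{cuts}, since $\rho,\kappa\le\sigma$. Below the cut, on the lines of $I_\kappa$, the contribution is at most $e^{-cp}\cM^{1/2}$, by Lemmas \ref{focus} and \ref{low} and by \eqref{R1}. The exceptional lines contribute $\lesssim\cR$, by \eqref{loss2} and \eqref{long}.

On $\{f\le\frac12\}$ both $G(U)$ and $G(v_0f)$ vanish. Moreover $|\int_T(G(v_0f)-G(f))|\gtrsim|\vp_0|F/\la$. So Definition \ref{adm}(d) and \eqref{gain} give
\[
|\vp_0|\lesssim\Delta+p^2t^2+(\sigma\cM)^{1/2}+\cR .
\]
The last term may be replaced by $\min\{\cR,|\vp_0|\}$, which is $o(\cR^{1/2})$ because $\vp_0\to0$. For small $\sigma$ we conclude that
\begin{equation}\label{phi0}
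\vp_0^2\lesssim\sigma\cR+\Delta^2+p^4t^4 .
\end{equation}

\medskip
\textit{Step five: the low levels.} The negative terms still to be estimated are $\mathrm{Err}$ and the integral $\iint_Z|\Phi_a|(Y_2-Y_1)\dd a\dd\nu$. Put $m=\max\{|U|,f\}$. By Taylor's formula their sum is at most
\[
p^C\int_Z\de^2m^{p-2}\dd x+e^{-cp}d^2 .
\]
We show that
\begin{equation}\label{loss3}
\int_Z\de^2m^{p-2}\dd x\le e^{-cp}r^p,\qquad\text{where }r^p:=\cM+d^2 .
\end{equation}
If $r=0$ this follows from \eqref{supde}, so let $r>0$. On $Z\cap\{f>\frac12\}$ we have $m\le1-c\rho$ and $u^p\ge c_\kappa$, and \eqref{supde} suffices. On $\{f\le\frac12\}$ we claim that
\begin{equation}\label{mm}
m\le0.87\max\{r,u_*(f)\}.
\end{equation}
By Lemma \ref{low}, only the case $f\le0.1$ and $r<0.35$ needs proof.

Consider the fixed domain $A=T\cap\{|x|>0.82\}$, for which $\{f\le0.1\}\subset A\subset\{f\le0.3\}$. By \eqref{R3}, and since $d=o(r)$, we have $\|\nabla\de\|_{L^p(A)}\le(2+o(1))r$. On $A\cap\{|x|<0.89\}$ we have $u\ge0.39$. So, by \eqref{supde}, the integral of $\de^2$ over this set is $\lesssim(r/0.39)^p=o(r^2)$. Hence the functions $\de/r$ are precompact in $C(\overline A)$. Each limit has gradient at most $2$ and vanishes for $|x|\le0.89$. Integrating along rays gives $|\de|\le0.54r$ in $A$ for large $p$. Now if $|U|>3f$, then $m\le\frac32|\de|\le0.81r$. Otherwise $m\le3f\le0.77u_*(f)$. This proves \eqref{mm}.

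Where $m\le0.87r$, the integrand in \eqref{loss3} is at most $4(0.87r)^p$. Elsewhere $m\le0.87u_*(f)$. By Lemma \ref{basic}, we have $u_*(f)/u\le\min\{1+o(1),C(1-x_1)\}$ and $u\ge f\gtrsim(1-x_1)^C$. Hence $m^{p-2}\lesssim0.88^pu^p$ at these points. Now \eqref{loss3} follows from \eqref{meas} and \eqref{supde}.

\medskip
\textit{Step six: conclusion.} Integrate \eqref{Lreg} and \eqref{Lexc} with respect to $\nu$. Then insert \eqref{gain}, \eqref{loss1}, \eqref{loss2}, \eqref{phi0} and \eqref{loss3}. We obtain
\[
\cS\ge(1-C\sigma)\cR+c\,p^2t^2-C(\Delta^2+d^2+p^4t^4).
\]
Since $\sigma$ is small and $pt\to0$, this contradicts the choice of the sequence. \qed

\section{Clusters with arbitrary chambers}\label{sec5}

\subsection{Technical lemmas}
\begin{lemma}\label{morrey}
Let $E$ be bounded and open with $\la_1^{(p)}(E)\le p^3$. Let $w\ge0$ be a first eigenfunction, extended by zero, with $\max w=1$. Then, for $|x-x'|\le5$,
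\[
|w(x)-w(x')|\le\Big(1+C\frac{\log p}p\Big)|x-x'|^{1-2/p}.
\]
In particular $w(x)\le\dist(x,E^c)+C\frac{\log p}p$.
\end{lemma}
\begin{proof}
Testing the equation with $w\,e^{-|\cdot-x|/2}$ gives $\int_{B(x,10)}|\nabla w|^p\lesssim p^3$. Consider the rhombus with diagonal $[x,x']$ and width $|x-x'|/p$. Integrate $|\nabla w|$ along the broken lines from $x$ to $x'$ with a corner on the short diagonal, average, and apply H\"older's inequality. This gives $|w(x)-w(x')|\le(Cp)^{1/p}|x-x'|^{1-2/p}\|\nabla w\|_{L^p(B(x,10))}$.
\end{proof}

\begin{lemma}\label{vor}
For every small $\e_0>0$ there is $c>0$ such that the following holds for large $p$. Let $y$ belong to a finite set with mutual distances at least $2-4\beta$. Let $V$ be its Voronoi cell intersected with $B(y,2)$.
\begin{itemize}
\item[(i)] Suppose that six other points lie at distances $2+D_k\le2+\e_0$ from $y$. Then they are within $C(\beta+\max|D_k|)$ of the vertices of a regular hexagon of radius $2$ centred at $y$. No further point lies in $B(y,3)$, the set $V$ is a hexagon, and
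\[
|V|\ge|K|+\frac1{\sqrt3}\sum_kD_k-C\sum_kD_k^2 .
\]
\item[(ii)] Otherwise $|V|\ge|K|+c$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The six angles $\alpha_k$ at $y$ add up to $2\pi$, and each is at least $\pi/3-C(\beta+\max|D_k|)$. This gives the geometric statements. The area is a smooth function of $(D_k,\alpha_k)$, whose derivative in $D_k$ at the regular configuration is $1/\sqrt3$. For $D=0$ it equals $\sum\tan(\alpha_k/2)\ge|K|+c\sum(\alpha_k-\pi/3)^2$. The last sum absorbs the mixed terms.

(ii) In a packing of unit discs every Voronoi cell has area at least $|K|$, with equality only for the circumscribed regular hexagon \cite{FT72}. A cell reaching $\pa B(y,2)$ has truncated area at least $\sqrt3+2\pi/3>|K|$. The claim follows by compactness.
\end{proof}

Let $e_1,\dots,e_6$ be unit vectors at consecutive angles $\pi/3$, with indices taken modulo $6$. For $h\in\R^6$ the sets
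\[
C_k=\{x\ |\ x\cdot e_k-h_k\ge x\cdot e_l-h_l\ \text{ for all }l\}
\]
tile the plane. We call them a \textit{fan} centred at $0$. The \textit{apex} $z_k$ is the point where equality holds for $l=k\pm1$. These two constraints define a cone with vertex $z_k$, axis $e_k$ and opening $\pi/3$. The other three have normals within $\pi/6$ of $e_k$, and may cut off the tip of this cone.

\begin{lemma}\label{fan}
We have $\sum_kz_k\cdot e_k=0$ and $\max_{k,l}|z_k-z_l|\lesssim\sum_k\dist(z_k,C_k)$.
\end{lemma}
\begin{proof}
Since $e_{k-1}+e_{k+1}=e_k$, we have $z_k\cdot e_k=2h_k-h_{k-1}-h_{k+1}$. This gives the first claim. Both $z_k$ and $z_{k+1}$ lie on the line $x\cdot(e_k-e_{k+1})=h_k-h_{k+1}$, so $z_{k+1}-z_k=s(e_k+e_{k+1})$ for some $s$. If $s>0$, then $z_k$ violates the constraint $l=k+2$ of $C_k$ by $\frac32s$. If $s<0$, then $z_{k+1}$ violates the constraint $l=k-1$ of $C_{k+1}$ by $\frac32|s|$.
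\end{proof}

\subsection{Proof of Theorem \ref{main2}}
\textit{Step one: reduction.} Write $\la_i=\la_1^{(p)}(\E(i))=\la r_i^{-p}$. We shall prove that, if
\begin{equation}\label{range}
(1+p/2)^{-1/p}\le r_i\le1+2/p\qquad\text{for all }i,
\end{equation}
then
\begin{equation}\label{area}
|\Om^+|\ge|K|\sum_i(2r_i-1)-C\sum_i(r_i-1)^2 .
\end{equation}
This implies the theorem. Indeed, chambers with $r_i^{-p}>1+p/2$ can be omitted from \eqref{finite}. A chamber with $r_i>1+2/p$ can be cut by a moving half-plane until $r_i=1+2/p$, because the eigenvalue varies continuously. Finally, with $\bar r=\min\{r,1+2/p\}$ and $p$ large,
\[
r^{-p}\ge1-p(\bar r-1)+Cp(\bar r-1)^2 .
\]
So we assume \eqref{range}. In particular $|r_i-1|\lesssim\frac{\log p}p=o(\beta)$.

\medskip
\textit{Step two: the centres.} Let $f_i\ge0$ be a first eigenfunction of $\E(i)$ with maximum $1$. Call a chamber \textit{double} if it contains two disjoint discs of radius $1-\beta$. In that case we mark the centres of both discs. Otherwise call it \textit{single}, and mark a maximum point $x_i$ of $f_i$. By Lemma \ref{morrey}, the discs of radius $1-\beta$ around the marked points, which we call \textit{centres}, lie in their chambers and are disjoint.

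A centre is \textit{good} if it belongs to a single chamber and six other centres lie within distance $2+\e$ of it. These are its \textit{neighbours}, which we number counterclockwise $j(1),\dots,j(6)$. Let $\cB$ be the set of the centres which are not good. If $x_i$ is good, then
\begin{equation}\label{conc}
f_i<1-\beta/2\qquad\text{outside }B(x_i,C\e).
\end{equation}
Indeed, if $f_i(x)\ge1-\beta/2$, then $B(x,1-\beta)\subset\E(i)$. So $x$ is within distance $2$ of $x_i$ and at distance at least $2-2\beta$ from the six neighbours. By Lemma \ref{vor}(i), $|x-x_i|\lesssim\e$.

\medskip
\textit{Step three: the fans.} For each good $i$, choose $\alpha_i>0$ so that the measure $G(\alpha_if_i)\dd x$ on $B(x_i,\frac12)$ has mass $r_i^2\int_KG(f)$. By Lemma \ref{morrey}, $\alpha_i=1+O(\frac{\log p}p)$.

To each good $i$ attach a vector $h^i\in[0,C_2\e]^6$, with $C_2$ large, and a unit vector $e_1^i$ within an angle $\frac12$ of $x_{j(1)}-x_i$. These define a fan centred at $x_i$, with apexes $z_k^i$. Let $m_k^i$ be the fraction of the above measure in its $k$-th cell. Let $y_i$ be the projection of $z_1^i$ on $\overline{B(x_i,\beta)}$. For the centres in $\cB$ put $y_j=x_j$. Consider the map
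\[
e_1^i\longmapsto\frac{y_{j(1)}-y_i}{|y_{j(1)}-y_i|},\qquad h_k^i\longmapsto\text{the projection of }h_k^i+m_k^i-\tfrac16\text{ on }[0,C_2\e].
\]
It is continuous, so by Brouwer's theorem it has a fixed point. There, all $m_k^i$ equal $\frac16$. Otherwise $m_k^i>\frac16>m_l^i$ for some $i,k,l$, so that $h_k^i=C_2\e$ and $h_l^i=0$. The $k$-th cell would then miss $B(x_i,C_2\e/2)$, and \eqref{conc} would give $m_k^i=o(1)$.

Let $V_j$ be the truncated Voronoi cells of the points $y_j$, as in Lemma \ref{vor}. They are contained in $\Om^+$. For a good $i$ and a neighbour $j$ put
\[
D_{ij}=|y_i-y_j|-2,\qquad S_{ij}=|y_i-y_j|-r_i-r_j,\qquad A_{ij}=1-\sqrt p\,S_{ij},
\]
where $r_j$ refers to the chamber containing $x_j$. Put also
\[
d_i=\max_k|y_{j(k)}-y_i-2e_k^i|+|r_i-1|,\qquad\theta_i=\max_k|z_k^i-y_i| .
\]
All of $|D_{ij}|$, $|S_{ij}|$, $d_i$, $\theta_i$ are $\lesssim\e$. Hence $|A_{ij}-1|\lesssim p^{-1/10}$. The weights $A_{ij}$ will produce a gain of order $\sqrt p\,S_{ij}^2$, which absorbs the quadratic errors.

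\medskip
\textit{Step four: the inequality in a good cell.} Let $q=\frac{p-2}{p-1}$. For good indices set $w_i=r_i^q\alpha_if_i$, and
\[
U_i=w_i-\sum_{l\ne i,\ l\text{ good}}w_l,\qquad E_i=\frac1F\sum_{l\text{ good}}\int_{V_i}\big(|\nabla w_l|^p-\la_lw_l^p\big)\dd x .
\]
Let $N_{ij}$ be $p$ times the integral of $U_i$ on the side of $V_i$ facing $y_j$, with respect to the affine image of $\nu$. Let $p_*=(p-1)\int u(1,\tau)\dd\nu$. By Lemma \ref{beam}, $p_*=p+O(1)$. We claim that
\begin{equation}\label{cell}
\frac{E_i}{p_*}+\sum_j\Big[\frac{A_{ij}^{1/p'}N_{ij}}{p_*}+A_{ij}\Big(\frac{|y_i-y_j|}2-r_i\Big)\Big]\ge-Cd_i^2-\frac{\sqrt p}{10}\sum_jS_{ij}^2,
\end{equation}
where $j$ runs over the neighbours of $i$.

We drop the superscript $i$. Let $\Pi_k(x)=z_k+r_iO_kx$, where the rotation $O_k$ maps $e$ to $e_k$, and let $T_k'=T\cap\Pi_k^{-1}(C_k)$. Let $P_k$ be the vertex of $V_i$ between the sides $k$ and $k+1$. Put $v_\pm=(1,\pm1/\sqrt3)$ and $P_k'=\Pi_k(0.97v_+)$. Triangulate $T\cap\{x_1\ge0.95\}$ in a fixed way, with vertices $0.95v_\pm$, $0.97v_\pm$ and $v_\pm$. Let $\Psi_k$ be the identity on $\{x_1\le0.95\}$ and affine on each triangle, such that $\Pi_k\circ\Psi_k$ maps
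\[
0.97v_+\mapsto P_k',\qquad0.97v_-\mapsto P_{k-1}',\qquad v_+\mapsto P_k,\qquad v_-\mapsto P_{k-1}.
\]
Then $\|D\Psi_k-\mathrm{Id}\|_\infty\lesssim d_i+\theta_i$, and the six sets $\Pi_k\Psi_k(T_k')$ tile $V_i$. With $j=j(k)$, define
\[
U^k=A_{ij}^{-1/p}\,r_i^{-q}\ U_i\circ\Pi_k\circ\Psi_k .
\]

The triple $(T_k',\Psi_k,U^k)$ is admissible, with an absolute constant $C_0$. Indeed, Lemma \ref{morrey} gives \eqref{obst}, because $f_i(x_i)=1$, the function $f_i$ vanishes on $B(x_j,1-\beta)$, and the other eigenfunctions vanish on $B(x_i,1-\beta)$. It also gives \eqref{hold}, since only $w_i$ is present where $x_1\le0.7$. Finally $m_k=\frac16$ gives $\Delta\lesssim|A_{ij}-1|$.

Let $\cS_k$ be the corresponding value of $\cS$. Since $pq+2-p=q$ and $\la_lr_i^p\le p^5$, a change of variables gives
\begin{equation}\label{scal}
E_i+\sum_jA_{ij}^{1/p'}N_{ij}+r_i^q\sum_kA_{ij(k)}\cD(\Psi_k)\ge r_i^q\sum_kA_{ij(k)}\cS_k .
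\end{equation}
The right side is at least
\begin{equation}\label{gain2}
c\min\{p\theta_i,p^2\theta_i^2\}-Cp\sum_jS_{ij}^2 .
\end{equation}
To see this, let $\bar t=\sum_k\dist(z_k,C_k)$. If $|z_1-x_i|\le\max\{\beta,C\bar t\}$, then $\theta_i\lesssim\bar t$ by Lemma \ref{fan}, and \eqref{tri} applies. Otherwise $|z_k-x_i|\gtrsim\theta_i+\beta$ for all $k$. In that case we use \eqref{tri2} for the piece containing $x_i$, and \eqref{tri} for the others.

It remains to expand $\cD$. With $X=\Psi_k-\mathrm{id}$,
\[
\cD(\Psi_k)=\frac1F\int_T\big[p\,u^p\,n\otimes n+(\la f^p-u^p)\mathrm{Id}\big]:DX\dd x+O\big(p(d_i+\theta_i)^2\big).
\]
The tensor in brackets is divergence free, so the integral reduces to boundary terms. On the base $X$ is affine and $g$ is even, so the contribution is $p_*\,X(e)\cdot e$. On a wall only the normal component of $X$ enters. By construction, the contributions of two adjacent pieces along their common wall are opposite. By Lemma \ref{basic}(iv), each of them is at most $d_i+\theta_i$ in absolute value. Finally
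\[
r_i^q\,X(e)\cdot e=\frac{|y_i-y_{j(k)}|}2-r_i-(z_k-y_i)\cdot e_k+O\big((d_i+\theta_i)^2\big),
\]
and $\sum_k(z_k-y_i)\cdot e_k=0$ by Lemma \ref{fan}. Hence the last sum on the left of \eqref{scal} equals $p_*\sum_jA_{ij}(\frac12|y_i-y_j|-r_i)$, up to an error
\[
Cp(d_i+\theta_i)^2+C\sqrt p\sum_j|S_{ij}|(p\theta_i+d_i)\le Cp\,d_i^2+Cp^{3/2}\theta_i^2+\frac{p^{3/2}}{20}\sum_jS_{ij}^2 .
\]
Since $\theta_i\lesssim\e$, we have $p^{3/2}\theta_i^2=o(\min\{p\theta_i,p^2\theta_i^2\})$. So \eqref{gain2} gives \eqref{cell}.

\medskip
\textit{Step five: summation.} Let $\cG$ be the union of the good cells $V_i$. Each $w_l$ satisfies $\int_{\R^2}(|\nabla w_l|^p-\la_lw_l^p)=0$, and $w_l\le1-\beta/3$ outside $\cG$ by \eqref{conc}. Therefore
\[
\sum_iE_i\le p^{-2}|\Om\setminus\cG| .
\]
Call a pair of neighbours \textit{inner} if both are good, and \textit{outer} if only $i$ is good. There are at most $6\#\cB$ outer pairs. For an inner pair $U_i+U_j\le0$, and $\nu$ is even, so $N_{ij}+N_{ji}\le0$. For an outer pair, Lemma \ref{morrey} gives $U_i(x)\le|x-y_j|-1+C\beta$ on the common side. Since $\e^2+\int\tau^2\dd\nu\lesssim\beta$, we get $N_{ij}\le p(\frac12D_{ij}+C\beta)$. Now sum \eqref{cell} over the good $i$, and use $A_{ij}S_{ij}=S_{ij}-\sqrt p\,S_{ij}^2$. We obtain
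\begin{equation}\label{sum}
\sum_{\rm inner}S_{ij}+\sum_{\rm outer}D_{ij}\ge\frac45\sqrt p\sum_{\rm pairs}S_{ij}^2-C\sum_id_i^2-C\beta\,\#\cB-p^{-2}|\Om\setminus\cG| .
\end{equation}

If all the neighbours of $i$ are good, the twelve sides of the six triangles around $y_i$ are inner pairs. Their lengths determine the configuration in a Lipschitz way, because $e_1^i$ points to $y_{j(1)}$. For the other good $i$ we have $d_i^2\lesssim\e^2\le\beta$. Thus
\[
\sum_id_i^2\lesssim\sum_{\rm pairs}S_{ij}^2+\sum_i(r_i-1)^2+\beta\,\#\cB .
\]
Add the inequalities of Lemma \ref{vor}(i) over the good cells and insert \eqref{sum}. Each inner pair is counted twice, and $12/\sqrt3=2|K|$. We find
\begin{multline*}
|\cG|+2p^{-2}|\Om\setminus\cG|\ge|K|\sum_{i\text{ good}}(2r_i-1)-C\sum_i(r_i-1)^2\\
+\sum_{\rm outer}\Big(\frac{\sqrt p}2S_{ij}^2-\frac{D_{ij}}{\sqrt3}\Big)-C\beta\,\#\cB .
\end{multline*}
The cells $V_j$ with $j\in\cB$ lie in $\Om^+\setminus\cG$ and have bounded area. Hence
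\begin{equation}\label{last}
|\Om^+|\ge|K|\sum_{i\text{ good}}(2r_i-1)-C\sum_i(r_i-1)^2+\sum_{j\in\cB}(\Xi_j-C\beta),
\end{equation}
where
\[
\Xi_j=|V_j|+\sum_{i:\ (i,j)\text{ outer}}\Big(\frac{\sqrt p}2S_{ij}^2-\frac{D_{ij}}{\sqrt3}\Big).
\]

In case (ii) of Lemma \ref{vor} we have $\Xi_j\ge|K|+c/2$. Consider case (i). Each of the six points around $y_j$ contributes to $\Xi_j-|K|$ at least $\frac14\sqrt p\,D_k^2-C\beta$ if it is good. If it is not good, it contributes at least $\frac12(D_k)_+-C\beta$, provided $\e_0$ is small. So $\Xi_j\ge|K|-C\beta$ in all cases, and the two centres of a double chamber contribute more than $|K|(2r_j-1)$ to \eqref{last}.

If $j\in\cB$ belongs to a single chamber and is in case (i), then some $D_k$ is at least $\e-2\beta$. Therefore $\Xi_j\ge|K|+c\sqrt p\,\e^2-C\beta$. Since $\sqrt p\,\e^2=p^{-7/10}$ is much larger than $\beta$, this centre too contributes more than $|K|(2r_j-1)$. This proves \eqref{area}, and the theorem. \qed

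\section{The asymptotic behavior of $\La_N^{(p)}$}\label{sec6}
\begin{proof}[Proof of Theorem \ref{main1}]
(i) Let $\Om_N$ be the dilate of $\Om$ with area $N|K|$. Take a maximal $1$-separated family of points $x$ with $B(x,\frac12)\subset\Om_N$ and $\dist(x,\pa\Om_N)<3$. The discs $B(x,4)$ cover $\Om_N^+\setminus\Om_N$, and the discs $B(x,\frac12)$ are disjoint. Hence
\[
|\Om_N^+\setminus\Om_N|\le64\,\big|\{x\in\Om_N\ |\ \dist(x,\pa\Om_N)<4\}\big| .
\]
Divided by $N$, the right side tends to $0$ as $N\to\infty$. So Theorem \ref{main2} gives
\[
\liminf_{N\to\infty}M_N^{(p)}(\Om_N)\ge\liminf_{N\to\infty}\frac{\La_N^{(p)}(\Om_N)}N\ge\la .
\]
Conversely, for $r<1$ and $N$ large, $\Om_N$ contains $N$ disjoint translates of $rK$. Hence $\limsup_NM_N^{(p)}(\Om_N)\le\la$. Scaling back and using $\la|K|^{p/2}=\la_1^{(p)}(H)$ proves (i).

(ii) The hexagons give the upper bounds. Let $\E$ be any $N$-cluster in $\Om$. Choose a sublattice of the period lattice of the honeycomb, of index $N'$, along which the translates of $\Om$ are disjoint. Put a copy of $\E$ in each translate, and keep the remaining hexagons as chambers. A block of $k\times k$ periods contains $k^2N'$ chambers, and its enlargement has area $k^2N'|K|+O(k)$. Apply \eqref{finite} to this block, divide by $k^2$ and let $k\to\infty$. We get
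\[
\sum_{i=1}^N\la_1^{(p)}(\E(i))+(N'-N)\la\ge N'\la .
\]
So $NM_N^{(p)}(\Om)\ge\La_N^{(p)}(\Om)\ge N\la$.
\end{proof}

\end{document}
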